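\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Sq}{Sq}
\newcommand{\mF}{\mathbb F}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mN}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{/\!/}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\MStr}{\mathit{MString}}
\newcommand{\BStr}{\mathit{BString}}
\newcommand{\BUs}{BU\langle 6\rangle}
\newcommand{\MUs}{MU\langle 6\rangle}
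\newcommand{\cov}[1]{^{\langle #1\rangle}}

\title{A spectrum-level splitting of string bordism with $DA(1)$ coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1967, Anderson, Brown and Peterson decomposed $2$-local spin bordism into connective covers of $ko$ and Eilenberg--MacLane spectra. For string bordism, decompositions in all degrees have been available only at odd primes or after chromatic localization. In this paper, we split $\MStr\wedge DA(1)$ at the prime $2$ into explicit Adams covers of $\tmf_1(3)$ and suspensions of $H\mF_2$. Here $DA(1)$ is the eight-cell complex with $\tmf\wedge DA(1)\simeq\tmf_1(3)$. We deduce that the torsion in the string bordism ring has exponent exactly $24$, and that the $2$-local orientation $\MStr\to\tmf$ has a section up to multiplication by $8$.
\end{abstract}

\maketitle
\tableofcontents

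\section{Introduction}

\subsection{Motivation}
Most of what is known about spin bordism at the prime $2$ comes from the splitting of Anderson, Brown and Peterson \cite{ABP}. It shows, for example, that all torsion in the spin bordism ring has order $2$. Finding a counterpart for string bordism is a long-standing problem.

At primes $p\geq5$ string bordism is torsion free \cite{Giambalvo,Hovey}. At the prime $3$, Hovey and Ravenel showed that $\MStr$ becomes a sum of suspensions of $BP$ after smashing with a three-cell complex, and that its torsion is annihilated by $3$ \cite{HR}.

Much less is known at the prime $2$, where $\MStr$ has cohomology in odd degrees. Bahri and Mahowald split $A\mm A(2)$ off its cohomology \cite{BM}, and Pengelley showed that the whole cohomology is induced from $A(2)$ \cite{Pengelley}. The homotopy groups have been computed in a finite range \cite{Giambalvo,GM}. Laures constructed Pontryagin classes in $\mathit{TMF}_1(3)$ \cite{Laures}. Laures and Schuster then split $\MStr$ $K(2)$-locally after smashing with a spectrum related to the Thom spectrum over $\Omega SU(4)$ \cite{LS}, and Tokic did so after a finite Galois extension of the $K(2)$-local sphere \cite{Tokic}. As far as we know, there has been no $2$-primary analogue of the Hovey--Ravenel splitting for $\MStr$, and no bound on the order of its $2$-torsion. We supply both.

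Our approach comes from the study of cooperations. Li, Petersen and Tatum \cite{LPT}, extending work of Mahowald and Kane \cite{Mahowald,Kane}, split $ku_{\mathbb R}\wedge ku_{\mathbb R}$ into Adams covers and Eilenberg--MacLane spectra. They use Margolis homology to replace the homology by a sum of lightning flash modules, up to free summands, and then realize each piece through an Adams spectral sequence. We show that string bordism has the same structure one chromatic height higher. Even the indices of the Adams covers are again $2$-adic valuations of factorials.

\subsection{Main results}
We work $2$-locally. The spectrum $\tmf_1(3)$ is a form of $BP\langle2\rangle$. Its $m$-th Adams cover $\tmf_1(3)\cov m$ has homotopy $(2,v_1,v_2)^m\subset\mZ_{(2)}[v_1,v_2]$.

Let $J$ be a partition, possibly empty, whose parts are all at least $4$. Write $|J|$ for the sum of its parts and $n_j$ for the number of parts equal to $j$. Set
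\begin{equation}\label{eq:mJ}
m(J)=\sum_{a\geq2}\nu_2\big((2n_{2^a+1})!\big).
\end{equation}
Thus only the parts $5,9,17,33,\dots$ contribute to $m(J)$.

\begin{thm*}[Theorem \ref{thm:main}]
There is a $2$-local splitting
\[
\MStr\wedge DA(1)\simeq\bigvee_J\Sigma^{4|J|}\tmf_1(3)\cov{m(J)}\vee V,
\]
where $J$ ranges over the partitions with all parts at least $4$, and $V$ is a sum of suspensions of $H\mF_2$.
\end{thm*}

The maps to the Adams covers are given by polynomials in Chern classes, and the summands of $V$ are counted in Remark \ref{rem:V}. The splitting has consequences for $\MStr$ itself. The first is an integral statement.

\begin{thm*}[Theorem \ref{thm:torsion}]
The torsion subgroup of $\Omega_*^{\mathrm{String}}$ is annihilated by $24$, and by no smaller positive integer.
\end{thm*}

The second concerns the Ando--Hopkins--Rezk orientation $\sigma\colon\MStr\to\tmf$ \cite{AHR}. It is conjectured to split \cite{DevThom}, and it is known to be surjective on homotopy groups \cite{DevAHR}.

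\begin{cor*}[Corollary \ref{cor:section}]
The map $\sigma\wedge DA(1)$ has a section, and there is a map $g\colon\tmf\to\MStr$ with $\sigma g=8$.
\end{cor*}

We also determine the $2$-primary integrality relations among the Pontryagin numbers of string manifolds, up to a factor of $8$ (Corollary \ref{cor:numbers}).

\subsection{New directions}
We do not split $\MStr$ itself, and we do not prove that $\sigma$ has a section. The classes constructed below are not chosen compatibly with descent from $\tmf_1(3)$ to $\tmf$. A natural intermediate problem is to refine them to Real classes. The $C_2$-equivariant Margolis homology of \cite{LPT} may be useful there.

\subsection{Outline of the paper}
Section \ref{sec:spin} recalls the spin case and explains what changes for string bordism. Section \ref{sec:prelim} collects the results we cite. Section \ref{sec:homology} contains the Margolis homology computations. We construct the splitting in Section \ref{sec:split} and deduce its consequences in Section \ref{sec:cons}.

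\subsection{Notation}
Spectra are $2$-local and cohomology has $\mF_2$ coefficients unless we say otherwise.
\begin{enumerate}
\item $A$ is the Steenrod algebra, and $E=E(Q_0,Q_1,Q_2)\subset A(2)$.
\item $P=A\mm E(Q_0,Q_1,\dots)$ is the quotient through which $A$ acts on evenly graded modules. Its dual is $P_*=\mF_2[t_1,t_2,\dots]$, with $|t_k|=2^{k+1}-2$. The subalgebra of $P$ generated by $\Sq^2$ and $\Sq^4$ is $P(1)=A(2)\mm E$.
\item $\cM(L,Q)$ is the Margolis homology of $L$ with respect to $Q$.
\item $\alpha(n)$ is the number of ones in the binary expansion of $n$.
\item $R=\tmf_1(3)$, $v_0=2$, and $I=(v_0,v_1,v_2)\subset\pi_*R$.
\item For $\mu\in\mN^3$ we put $v^\mu=v_0^{\mu_0}v_1^{\mu_1}v_2^{\mu_2}$ and $|\mu|=\mu_0+\mu_1+\mu_2$. The standard basis of $\mN^3$ is $\epsilon_0,\epsilon_1,\epsilon_2$.
\end{enumerate}
All modules are bounded below and of finite type.

\section{The spin splitting}\label{sec:spin}
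This section is motivation and is not used in the proofs. Smashing the splitting of \cite{ABP} with the cone of $\eta$ gives
\[
\mathit{MSpin}\wedge C\eta\simeq\bigvee_J\Sigma^{4|J|}ku\vee V,
\]
where the parts of $J$ are at least $2$ and $V$ is a sum of suspensions of $H\mF_2$. The maps to $ku$ are monomials in Pontryagin classes, and the equivalence is checked in $Q_0$- and $Q_1$-homology. No Adams covers appear, because the classes $p_j\equiv w_{2j}^2$ with $j\geq2$ are algebraically independent in $H^*\mathit{BSpin}$.

For string bordism one expects to use the classes $p_j$ with $j\geq4$. These are no longer independent mod $2$. For example $w_{10}$ vanishes on $\BStr$, so $p_5$ has Adams filtration $1$. Its square has filtration $2$, and the leading term of the square is a sum of squares. Every square in $H^*\BStr$ is the reduction of a polynomial in Chern classes. So $p_5^2$ can be corrected to a class of filtration $3$, and repeating the step gives filtrations $7,15,\dots$. This is the source of \eqref{eq:mJ}. A similar correction of squares, with integer coefficients, appears in Thomas's work on $\mathit{BSpin}$ \cite{Thomas}.

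\section{Preliminaries}\label{sec:prelim}

\subsection{The spectra $R$ and $DA(1)$}
The commutative $\tmf$-algebra $R$ is complex oriented, with $\pi_*R=\mZ_{(2)}[v_1,v_2]$ and $H^*R=A\mm E$ \cite{LN}. We use a $2$-typical orientation, and take $v_1,v_2$ to be the Araki generators. We also have $H^*\tmf=A\mm A(2)$ \cite{Mathew}.

Let $\Phi$ be any finite spectrum whose cohomology is isomorphic to $A(2)\mm E$ as an $A(2)$-module. Both $DA(1)$ and its shifted Spanier--Whitehead dual have this property. The cells of $\Phi$ are even and lie in degrees $0$ through $12$, so the unit of $R$ extends to a map $\phi\colon\Phi\to R$. The induced map $\tmf\wedge\Phi\to R$ is an isomorphism in cohomology, hence an equivalence.

\subsection{Adams covers}
The following modules play the part of the lightning flashes of \cite{LPT}.

\begin{definition}
Let $L(m)$ be the $E$-module with generators $g_\mu$ of degree $2\mu_1+6\mu_2$, for $|\mu|=m$, and relations
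\[
Q_0g_{\nu-\epsilon_0}+Q_1g_{\nu-\epsilon_1}+Q_2g_{\nu-\epsilon_2}=0\qquad(|\nu|=m+1).
\]
Terms with a negative index are omitted.
\end{definition}

Up to suspension, $L(m)$ is the $m$-th syzygy in the Koszul resolution of $\mF_2$. Hence $Q_0Q_1Q_2$ annihilates $L(m)$, and $\cM(L(m),Q_i)$ is one-dimensional. It is spanned by $g_{m\epsilon_i}$, which is a $Q_i$-cycle and a minimal generator.

Let $R=R\cov0\leftarrow R\cov1\leftarrow\cdots$ be the minimal Adams resolution. Then
\[
H^*R\cov m\cong A\otimes_EL(m),\qquad \pi_*R\cov m=I^m.
\]
For a space $X$ of finite type, the resulting Adams spectral sequence for $R^*X$ has
\[
E_1=H^*X[v_0,v_1,v_2],\qquad d_1=\textstyle\sum_i v_iQ_i.
\]
It is multiplicative from $E_2$ on, with the product induced by the commutative ring $E_1$.

Suppose $x\in R^*X$ has a lift to $R\cov m$ that pulls $g_\mu$ back to $y_\mu$. We then say that $x$ has \emph{filtration at least $m$}, with \emph{leading term} $\sum v^\mu y_\mu$. The leading term represents $x$ in $E_\infty$.

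If $H^*X$ is even, then $R^*X$ is a product of suspensions of $\pi_*R$, and the filtration is by powers of $I$ in each coordinate. Leading terms are then unique and multiplicative. The same holds for spectra with even cohomology.

\subsection{The cohomology of $\BStr$ and $\BUs$}
We use the following results of Stong \cite{Stong}. The map $H^*BO\to H^*\BStr$ is onto, and
\[
H^*\BStr=\mF_2[w_k:\alpha(k-1)\geq3],
\]
with the other $w_k$ decomposable. The cohomology of $\BUs$ is even. The image of $H^*BU$ in it is the sub-Hopf algebra
\[
C=\mF_2[c_k:\alpha(k-1)\geq2],
\]
in which the other $c_k$ are decomposable.

Realification gives a map $r\colon\BUs\to\BStr$, with $r^*w_{2k}=c_k$ and $r^*w_{2k+1}=0$. So $r^*$ has image $C$, and its kernel is the ideal generated by the odd-degree generators. Complexification $c\colon\BStr\to BU$ has $c^*c_k=w_k^2$ in mod $2$ cohomology. We write $U$ for the Thom classes of $\MStr$ and $\MUs$, both in mod $2$ cohomology and in $R$-cohomology. The latter come from $\sigma$.

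Pengelley \cite{Pengelley} proved that $H^*\MStr\cong A\otimes_{A(2)}N$ for an $A(2)$-module $N$. It follows that
\begin{equation}\label{eq:induced}
H^*(\MStr\wedge\Phi)\cong A\otimes_{A(2)}(N\otimes A(2)\mm E)\cong A\otimes_EN .
\end{equation}

\section{Homology results}\label{sec:homology}

\subsection{Margolis homology of induced modules}
We begin with a form of the Whitehead theorem for Margolis homology.

\begin{proposition}\label{prop:whitehead}
Let $L$ and $L'$ be $E$-modules with $Q_0Q_1Q_2L=0$. Let $f\colon A\otimes_EL\to A\otimes_EL'$ be an $A$-module map that is an isomorphism in Margolis homology for $Q_0$, $Q_1$ and $Q_2$. Then $f$ extends to an isomorphism $(A\otimes_EL)\oplus F\cong A\otimes_EL'$ with $F$ free.
\end{proposition}

\begin{proof}
If $s<t$ and $P^s_t\notin E$, then $\cM(A\mm E,P^s_t)=0$ \cite[Chapter 19]{Margolis}. Filtering by degree gives the same vanishing for any module induced from $E$. So $f$ is an isomorphism in $P^s_t$-homology for all $s<t$.

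Let $F$ be a minimal free cover of the cokernel of $f$, and lift it to $A\otimes_EL'$. The kernel $K$ of the resulting surjection has no Margolis homology. It is therefore free, and is a direct summand of $(A\otimes_EL)\oplus F$ \cite{AM,Margolis}. By minimality, $K\subset(A\otimes_EL)\oplus\bar AF$, where $\bar A$ is the augmentation ideal.

If $K\neq0$, some map $(A\otimes_EL)\oplus F\to\Sigma^dA$ sends an element of $K$ to $1$. It then sends an element of $1\otimes L$ to $1$. This contradicts $Q_0Q_1Q_2L=0$.
\end{proof}

The dual of $A\mm E$, with the differential $Q_i$, is the Koszul complex over $P_*$ on a regular sequence. Thus for $i=0,1,2$,
\begin{equation}\label{eq:AE}
\cM(A\mm E,Q_i)^*\cong P_*/(t_k^{2^i}:k+i\geq3).
\end{equation}
In particular $\cM(A\mm E,Q_i)$ is even and injects into $P$.

\begin{lemma}\label{lem:induced}
Let $i\in\{0,1,2\}$, and let $L$ be an $E$-module with $\cM(L,Q_i)$ even.
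\begin{enumerate}
\item As graded vector spaces, $\cM(A\otimes_EL,Q_i)\cong\cM(A\mm E,Q_i)\otimes\cM(L,Q_i)$.
\item Let $y\colon L\to W$ be a map to a trivial $E$-module that is injective on $\cM(L,Q_i)$. Then the induced map $A\otimes_EL\to P\otimes W$ is injective on $Q_i$-homology.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the antipode, and put $P^\beta=\chi\Sq(2\beta_1,2\beta_2,\dots)$. The products of the $P^\beta$ with monomials in $Q_3,Q_4,\dots$ form a basis of $A$ as a right $E$-module. Milnor's commutation formula \cite{Milnor} reads
\[
Q_iP^\beta=P^\beta Q_i+\sum_{k\geq1}P^{\beta-2^i\Delta_k}Q_{i+k},
\]
where $\Delta_k$ is the $k$-th unit vector.

Filter $A\otimes_EL$ by degree in $L$. The terms with $i+k\geq3$ preserve this degree and give the differential of $A\mm E$. The term $P^\beta Q_i$ raises it by $|Q_i|$, and the remaining terms raise it by more. So the spectral sequence starts from $\cM(A\mm E,Q_i)\otimes L$, and its next differential is $1\otimes Q_i$. The result is even, so there are no further differentials. This proves (1).

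For (2), filter $P\otimes W$ by degree in $W$. The map on $E_\infty$-pages is a tensor product of two injections.
\end{proof}

\subsection{The Margolis homology of string bordism}
For $i\in\{0,1,2\}$, $a\geq2$ and $b\geq0$, define
\[
k_i(a,b)=2^{a+b+1}+2^{i+b+1}-2^i+1 .
\]
Then
\begin{equation}\label{eq:k}
k_i(a,b+1)=2k_i(a,b)+2^i-1,\qquad\alpha\big(k_i(a,b)-1\big)=b+2 .
\end{equation}
For fixed $i$ these integers are distinct, and each is the index of a generator of $C$. Let $C^{(2)}\subset C$ be the subalgebra of squares. Let $W_i$ be the tensor product of $C^{(2)}$ with an exterior algebra on generators of degrees $2k_i(a,b)$.

\begin{proposition}\label{prop:bound}
In each degree, the dimension of $\cM(H^*(\MStr\wedge\Phi),Q_i)$ is at most that of $\cM(A\mm E,Q_i)\otimes W_i$.
\end{proposition}

\begin{proof}
The operation $Q_i$ annihilates $U$ and $H^*\Phi$. So the group in question is $\cM(H^*\BStr,Q_i)\otimes H^*\Phi$. Filter $H^*\BStr$ by powers of its augmentation ideal. Modulo decomposables,
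\[
Q_iw_{2k}\equiv w_{2l+1}\quad\text{where }l=k-1+2^i,\qquad\qquad Q_iw_{2k+1}\equiv0 .
\]
Here $w_{2k}$ is a generator when $\alpha(l-2^i)\geq2$, and $w_{2l+1}$ is a generator when $\alpha(l)\geq3$. The second condition implies the first, so every odd generator is hit. The homology of the associated graded algebra is therefore polynomial, on the $w_{2k}^2$ with $\alpha(l)\geq3$ and the $w_{2k}$ with $\alpha(l)\leq2$. Additively it is
\[
C^{(2)}\otimes\Lambda\big(w_{2k}:\alpha(l)\leq2\leq\alpha(l-2^i)\big).
\]
The condition on $l$ holds exactly when $l=2^e+2^d$, with either $e\geq d>i$ or $e>i>d\geq0$.

The solutions with $d>i$ and $e-d\geq2-i$ give $k=k_i(a,b)$, where $d=i+b+1$ and $e=a+b+1$. The other solutions give exterior generators in the following degrees, for $n\geq0$:
\[
\begin{array}{c|c|c}
i=0&i=1&i=2\\ \hline
8\cdot2^n,\ \ 12\cdot2^n&8\cdot2^n,\ \ 2^{n+4}-2&2^{n+4}-4,\ \ 2^{n+4}-2 .
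\end{array}
\]
Additively $H^*\Phi$ is exterior on generators of degrees $2$, $4$ and $6$. Adjoining these to the $i$-th column gives the Poincar\'e series of \eqref{eq:AE}.
\end{proof}

\subsection{A sub-Hopf algebra of $C$}
We now construct an even analogue of Pengelley's module. Let $C_*\subset H_*BU$ be the dual of $C$. It is a reduced Hopf algebra, so it is polynomial by Borel's theorem.

Let $u_n\in H_{2n}BU$ be the nonzero primitive. It lies in $C_*$ exactly when $\alpha(n-1)\geq2$. The classes $u_4$, $u_6$ and $u_{2^k-1}$ for $k\geq3$ are indecomposable in $C_*$. Indeed, they pair nontrivially with $c_4$, $c_6$ and the Newton classes $s_{2^k-1}$, which are primitive in $C$. They therefore belong to a set of polynomial generators.

\begin{definition}
Let $S=\mF_2[u_4,u_6,u_7,u_{15},u_{31},\dots]\subset C_*$, and let $D\subset C$ be the sub-Hopf algebra dual to $C_*\mm S$.
\end{definition}

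Let $\cV\colon C\to C$ be the Verschiebung, which is dual to squaring in $C_*$. It is the ring map with $\cV c_{2k}=c_k$ and $\cV c_{2k+1}=0$.

\begin{proposition}\label{prop:D}
The algebra $D$ has the following properties.
\begin{enumerate}
\item It contains $C^{(2)}$, and $\cV\colon D\to D$ is onto.
\item It is closed under Steenrod operations.
\item For each $a\geq2$, it contains a primitive element congruent to $c_{2(2^a+1)}$ modulo decomposables of $C$.
\item The map $P\otimes D\to CU\otimes H^*\Phi$ given by $\theta\otimes y\mapsto\theta(yU\otimes1)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The algebra $D$ is the common kernel of the cap products with the generators of $S$. These are derivations, so they annihilate squares. The map $\cV$ is onto because $C_*\mm S$ is polynomial.

(2) It suffices to show that $S$ is closed under the dual operations. We have $u_{2n}=u_n^2$. Dualizing the Wu formula gives $\Sq^{2j}_*u_n=\binom{n-j-1}{j}u_{n-j}$. If $n=2^k-1$, then $n-j-1$ is the binary complement of $j+1$. So the coefficient can be odd only when $j$ and $j+1$ share no binary digit, that is, when $j=2^l-1$. Hence the span of the classes $u_{2^k-2^l}$ is closed under the operations. Its intersection with the submodule $C_*$ consists of the degrees at least $8$, and generates $S$.

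(3) Take $\Sq^{2^{a+1}}\cdots\Sq^8\Sq^4c_4$. It is primitive, and the Wu formula gives the congruence. It lies in $D$ because no generator of $S$ has its degree.

(4) The algebra $C$ is free over $D$, with $C\mm D=S^*$. Filter the target by the ideals $D^{\geq d}C$, which are submodules by (2), and filter the source by degree in $D$. The associated graded map is the tensor product of $D$ with the map $P\to S^*U\otimes H^*\Phi$ that sends $1$ to $U\otimes1$.

Since $\Sq^2U=\Sq^4U=0$, acting on $U$ gives a coalgebra map $P\mm P(1)\to S^*U$. Its dual is an algebra map $S\to\mF_2[t_1^4,t_2^2,t_3,\dots]$. This is an isomorphism on indecomposables, because
\[
\Sq^8U=c_4U,\qquad\Sq^{12}U=c_6U,\qquad P^1_kU=s_{2^k-1}U,
\]
and $P^1_k$ is primitive in $P$. Thus $S^*U\cong P\mm P(1)$. Finally $P\mm P(1)\otimes H^*\Phi\cong P\otimes_{P(1)}H^*\Phi$, which is free on $U\otimes1$.
\end{proof}

\section{Splitting $\MStr\wedge DA(1)$}\label{sec:split}

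\subsection{Strategy}
For each partition $J$ we construct a class $x_J\in R^{4|J|}\BStr$ of filtration at least $m(J)$. It defines a map from $\MStr\wedge\Phi$ to the corresponding Adams cover. In \cite{LPT} the analogous maps come from the collapse of an Adams spectral sequence. Here we write them down in terms of Chern classes.

We compute all leading terms after restricting to $\BUs$, and arrange that their coefficients lie in $D$. Proposition \ref{prop:D} will then give injectivity on Margolis homology, and Proposition \ref{prop:bound} will give surjectivity. Below, ``decomposable'' means decomposable in $C$.

\subsection{Lifting squares}
Let $\psi$ be the automorphism of $R^*BU$ induced by complex conjugation. On a Chern root it is given by $z\mapsto[-1](z)$. The formal group law is additive modulo $I$, and every element of $\pi_*R$ of degree greater than $6$ lies in $I^2$. Hence
\[
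[-1](z)\equiv z-[2](z)\equiv z+v_0z+v_1z^2+v_2z^4\pmod{I^2}.
\]
It follows that
\begin{equation}\label{eq:psi}
\psi(x)\equiv x+\sum_{i=0}^2v_i\,\psi_i(\bar x)\pmod{I^2},
\end{equation}
where $\bar x\in H^*BU$ is the reduction of $x$, and $\psi_i$ is the derivation with $\psi_i(z)=z^{2^i}$.

Here $\psi_0$ is multiplication by half the degree, $\psi_1=\Sq^2$, and $\psi_2=P^1_2$. So each $\psi_i$ acts on $C$ and preserves $D$. For $i=1,2$ we have $\psi_ic_{2k}\equiv c_{2k+2^i-1}$ modulo decomposables.

\begin{lemma}\label{lem:square}
Let $k>0$ and $y\in H^{2k}\BStr$. Suppose that $\hat y\in D^{4k}$ satisfies $\cV\hat y=r^*y$. Then there is a class $q\in R^{4k}\BStr$ that reduces to $y^2$ and has the following property. For every lift $\tilde y\in R^{2k}\BUs$ of $r^*y$,
\[
r^*q-\tilde y^2\equiv v_0z_0+v_1z_1+v_2z_2\pmod{I^2},\qquad z_i\in D .
\]
Moreover, if $\hat y$ is indecomposable, then $z_i\equiv c_{2k+2^i-1}$ modulo decomposables.
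\end{lemma}

\begin{proof}
Lift $\hat y$ to $h\in R^{4k}BU$. Write $\bar h$ as a polynomial in the $c_n$, and let $y_0\in H^{2k}\BStr$ be the same polynomial in the $w_n$. Then $c^*h$ reduces to $y_0^2$, and $r^*y_0=\cV\hat y=r^*y$.

So $y-y_0$ is an element of even degree in the kernel of $r^*$. It is therefore a sum of monomials in the $w_n$, each with at least two factors of odd degree. Let $q_1\in R^{4k}\BStr$ be the corresponding sum of monomials in the $R$-theory classes $c^*c_n$. For odd $n$ we have $r^*c^*c_n\equiv0$ modulo $I$. Hence $r^*q_1\equiv0$ modulo $I^2$. Put $q=c^*h+q_1$. This class reduces to $y^2$.

It remains to compute $r^*c^*h$. The composite $cr$ classifies the sum of a bundle and its conjugate. Choose a homogeneous basis $\{e_\lambda\}$ of $H^*BU$ containing $1$, such that the kernel of $H^*BU\to C$ and the preimage of $D$ are both spanned by subsets of it. Choose lifts $\tilde e_\lambda\in R^*BU$, lifting $1$ to $1$, and write the coproduct as
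\[
\Delta h=\sum a_{\lambda\kappa}\,\tilde e_\lambda\otimes\tilde e_\kappa,\qquad a_{\lambda\kappa}=a_{\kappa\lambda}\in\pi_*R .
\]
Then $r^*c^*h$ is the restriction of $\sum a_{\lambda\kappa}\tilde e_\lambda\psi(\tilde e_\kappa)$. By \eqref{eq:psi}, modulo $I^2$ this equals
\begin{equation}\label{eq:expand}
\sum_\lambda a_{\lambda\lambda}\Big(\tilde e_\lambda^2+\sum_iv_i\,e_\lambda\psi_i(e_\lambda)\Big)
+\sum_{\lambda<\kappa}a_{\lambda\kappa}\Big(v_0\,e_\lambda e_\kappa+\sum_iv_i\,\psi_i(e_\lambda e_\kappa)\Big).
\end{equation}

Terms with $a_{\lambda\kappa}\in I$ contribute only squares to the coefficients of the $v_i$, and squares lie in $D$. Now suppose $a_{\lambda\kappa}\notin I$. Since $\Delta\hat y\in D\otimes D$, either one of $e_\lambda,e_\kappa$ vanishes in $C$, or both map into $D$. In either case $e_\lambda e_\kappa$ and $\psi_i(e_\lambda e_\kappa)$ map into $D$. When $\lambda=\kappa$, so does $e_\lambda\psi_i(e_\lambda)$.

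This leaves the terms $a_{\lambda\lambda}\tilde e_\lambda^2$ for $\lambda$ in the finite set $\Lambda=\{\lambda:a_{\lambda\lambda}\notin I\}$. The sum $\sum_{\Lambda}e_\lambda$ maps to $\cV\hat y=r^*y$. Any two lifts of $r^*y$ have the same square modulo $I^2$. So these terms add up to $\tilde y^2$ plus $v_0$ times a sum of products $e_\lambda e_\kappa$ with $\lambda,\kappa\in\Lambda$. Such products lie in $D$. This proves that $z_i\in D$.

All of the contributions above are decomposable, except those from the second sum in \eqref{eq:expand} in which one basis element is $1$. These add up to $v_0\hat y+\sum_iv_i\psi_i(\hat y)$, and $\psi_0(\hat y)=0$. If $\hat y$ is indecomposable then $\hat y\equiv c_{2k}$, and the last statement follows.
\end{proof}

\subsection{Classes of high Adams filtration}

\begin{proposition}\label{prop:rho}
For $a\geq2$ and $b\geq0$ there is a class $\rho_{a,b}\in R^{2^{b+2}(2^a+1)}\BStr$ of filtration at least $m=2^{b+1}-1$, such that the leading term of $r^*\rho_{a,b}$ has the following properties.
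\begin{enumerate}
\item All of its coefficients lie in $D$.
\item For $i=0,1,2$, the coefficient of $v_i^m$ is congruent to $c_{k_i(a,b)}$ modulo decomposables.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $b$. For $b=0$, apply Lemma \ref{lem:square} with $k=2^a+1$, with $y=0$ and $\tilde y=0$, and with $\hat y$ the primitive of Proposition \ref{prop:D}(3). The resulting class $q$ reduces to zero, so it has filtration at least $1$. Since $2k+2^i-1=k_i(a,0)$, we may take $\rho_{a,0}=q$.

Suppose that $\rho=\rho_{a,b}$ has been constructed, and let $\sum_{|\mu|=m}v^\mu y_\mu$ be a leading term for it. By (1), each $r^*y_\mu$ lies in $D$. By Proposition \ref{prop:D}(1), we can choose $\hat y_\mu\in D$ with $\cV\hat y_\mu=r^*y_\mu$. Let $q_\mu$ be the class given by Lemma \ref{lem:square}, and define
\[
\rho_{a,b+1}=\sum_{|\mu|=m}v^{2\mu}q_\mu-\rho^2 .
\]
The sum and the square both have filtration at least $2m$. Both are represented in the Adams spectral sequence of $\BStr$ by
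\[
\sum v^{2\mu}y_\mu^2=\Big(\sum v^\mu y_\mu\Big)^2 .
\]
Their difference therefore has filtration at least $2m+1=2^{b+2}-1$.

Write $r^*\rho=\sum v^\mu\tilde y_\mu$, where $\tilde y_\mu$ lifts $r^*y_\mu$. Then
\[
r^*\rho_{a,b+1}=\sum_\mu v^{2\mu}\big(r^*q_\mu-\tilde y_\mu^2\big)-2\sum_{\mu<\nu}v^{\mu+\nu}\tilde y_\mu\tilde y_\nu .
\]
Property (1) follows from Lemma \ref{lem:square}. The second sum contributes only decomposables to the leading term. The first sum contributes to the coefficient of $v_i^{2m+1}$ only through the class $z_i$ for $\mu=m\epsilon_i$. For this $\mu$ the class $r^*y_\mu$ is indecomposable by (2). Hence so is $\hat y_\mu$, since $\cV$ is a ring map. Property (2) now follows from Lemma \ref{lem:square} and \eqref{eq:k}.
\end{proof}

An integer $j\geq4$ satisfies $\alpha(j-1)\geq2$ exactly when it is not of the form $2^a+1$. For such $j$, put $\pi_j=c^*c_{2j}\in R^{4j}\BStr$. The reduction of $r^*\pi_j$ is $c_j^2$.

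Given a partition $J$ with parts at least $4$, write $n_{2^a+1}=\sum_b\delta_{a,b}2^b$ in binary, and define
\[
x_J=\prod_{\alpha(j-1)\geq2}\pi_j^{n_j}\ \prod_{a,b}\rho_{a,b}^{\delta_{a,b}}\ \in R^{4|J|}\BStr .
\]
Since $\nu_2((2n)!)=2n-\alpha(n)$, we have $\sum_{a,b}\delta_{a,b}(2^{b+1}-1)=m(J)$. So $x_J$ has filtration at least $m(J)$. Let $\sum v^\mu y_{J,\mu}$ be the leading term of $r^*x_J$. Its coefficients lie in $D$.

\begin{lemma}\label{lem:independent}
Fix $i\in\{0,1,2\}$. The elements $y_{J,m(J)\epsilon_i}$ are linearly independent, and their span has the same Poincar\'e series as $W_i$.
\end{lemma}

\begin{proof}
The coefficient of a pure power of $v_i$ is multiplicative. By Proposition \ref{prop:rho}(2), these coefficients for the classes $\rho_{a,b}$ belong to a set of polynomial generators of $C$. The algebra $C$ is free over $C^{(2)}$ on the square-free monomials in any such set. The monomials in the $c_j^2$ form a basis of $C^{(2)}$.
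\end{proof}

\subsection{The splitting}

\begin{theorem}\label{thm:main}
Let $\Phi$ be a finite $2$-local spectrum with $H^*\Phi\cong A(2)\mm E$ as an $A(2)$-module. There is an equivalence
\[
\MStr\wedge\Phi\simeq\bigvee_J\Sigma^{4|J|}R\cov{m(J)}\vee V,
\]
where $J$ ranges over the partitions with all parts at least $4$, and $V$ is a sum of suspensions of $H\mF_2$. The component indexed by $J$ lifts the class $x_JU\wedge\phi$.
\end{theorem}

\begin{proof}
The class $x_JU\wedge\phi\in R^{4|J|}(\MStr\wedge\Phi)$ has filtration at least $m(J)$. Choose a lift of each to the Adams cover. Only finitely many $J$ occur below any given degree, so the lifts assemble to a map
\[
f\colon\MStr\wedge\Phi\longrightarrow\bigvee_J\Sigma^{4|J|}R\cov{m(J)}.
\]
The target has cohomology $A\otimes_E\cL$, where $\cL=\bigoplus_J\Sigma^{4|J|}L(m(J))$.

Give $D$ the trivial $E$-action. Define $y\colon\cL\to D$ by sending the generator $g_\mu$ of the $J$-th summand to $y_{J,\mu}$. The restriction of $x_JU\wedge\phi$ to $\MUs\wedge\Phi$ has leading term $\sum v^\mu(y_{J,\mu}U\otimes1)$. So the composite of $f^*$ with restriction to $\MUs\wedge\Phi$ is
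\[
A\otimes_E\cL\xrightarrow{\ y\ }P\otimes D\xrightarrow{\ \cong\ }CU\otimes H^*\Phi\subset H^*(\MUs\wedge\Phi),
\]
where the isomorphism is that of Proposition \ref{prop:D}(4).

Fix $i\in\{0,1,2\}$. The classes $g_{m(J)\epsilon_i}$ form a basis of $\cM(\cL,Q_i)$. By Lemma \ref{lem:independent}, $y$ is injective on this group, and the group has the Poincar\'e series of $W_i$. By Lemma \ref{lem:induced}(2), the composite above is injective on $Q_i$-homology. Hence so is $f^*$. Lemma \ref{lem:induced}(1) and Proposition \ref{prop:bound} then show that $f^*$ is an isomorphism on $Q_i$-homology.

By \eqref{eq:induced} and Proposition \ref{prop:whitehead}, $f^*$ extends to an isomorphism from $(A\otimes_E\cL)\oplus F$, with $F$ free. A basis of $F$ defines a map $\MStr\wedge\Phi\to V$, where $H^*V=F$. Together with $f$, it gives a map of connective $2$-local spectra of finite type that is an isomorphism in mod $2$ cohomology. Such a map is an equivalence.
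\end{proof}

\begin{remark}\label{rem:V}
The theorem determines $V$. Put $e(t)=(1+t)(1+t^3)(1+t^7)$, and let $\ell_m(t)$ be the Poincar\'e series of $L(m)$. The Koszul resolution gives $\ell_0=1$ and
\[
\ell_m+t\,\ell_{m+1}=e(t)\sum_{|\mu|=m}t^{2\mu_1+6\mu_2}.
\]
Comparing Poincar\'e series with \eqref{eq:induced} gives
\[
e(t)\sum_n\dim(\pi_nV)\,t^n=\prod_k\frac1{1-t^k}-\sum_Jt^{4|J|}\ell_{m(J)}(t).
\]
The product is over the $k\geq16$ with $\alpha(k-1)\geq3$ for which $k+1$ is not a power of $2$. The first Adams cover with $m>0$ occurs in degree $20$, and the first summand of $V$ occurs in degree $49$.
\end{remark}

\section{Consequences for string bordism}\label{sec:cons}

\subsection{Homotopy groups and localization}

\begin{cor}\label{cor:homotopy}
There is an isomorphism
\[
\pi_*(\MStr\wedge\Phi)\cong\bigoplus_J\Sigma^{4|J|}(2,v_1,v_2)^{m(J)}\oplus\pi_*V .
\]
The mod $2$ Hurewicz map is injective on the torsion subgroup, and the Adams spectral sequence collapses at $E_2$. After $E(2)$-localization, $\MStr\wedge\Phi$ becomes $\bigvee_J\Sigma^{4|J|}L_2R$.
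\end{cor}

\begin{proof}
Each $R\cov m$ has torsion-free homotopy and an Adams $E_2$-page concentrated in even stems. The cofiber of $R\cov m\to R$ is built from finitely many suspensions of $H\mF_2$, which is $E(2)$-acyclic.
\end{proof}

\subsection{Torsion}
To remove $\Phi$ we use the following map. Let $\iota\colon S^0\to\Phi$ be the inclusion of the bottom cell.

\begin{lemma}\label{lem:eight}
There is a map $\gamma\colon\Phi\to\MStr$ with $\gamma\iota=8$. It is zero in mod $2$ cohomology.
\end{lemma}

\begin{proof}
The $\tmf$-algebra $R\simeq\tmf\wedge\Phi$ is a dualizable module of Euler characteristic $8$. So the trace $R\to\operatorname{End}_{\tmf}(R)\to\tmf$ sends $1$ to $8$. Precomposing with $\phi$ gives a map $\Phi\to\tmf$ of degree $8$ on the bottom cell.

Below degree $16$, both $H^*\MStr$ and $H^*\tmf$ have the basis obtained by applying $1,\Sq^8,\Sq^{12},\Sq^{14},\Sq^{15}$ to the bottom class. So $\sigma$ is an isomorphism in cohomology in this range. Since $\Phi$ has dimension $12$, our map lifts to $\gamma\colon\Phi\to\MStr$. We have $\gamma^*U=0$, and $U$ generates $H^*\MStr$ in this range. Hence $\gamma^*=0$.
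\end{proof}

\begin{theorem}\label{thm:torsion}
The torsion subgroup of the integral string bordism ring $\Omega^{\mathrm{String}}_*$ has exponent $24$.
\end{theorem}

\begin{proof}
Let $x\in\pi_n\MStr_{(2)}$ be torsion. The product $x\gamma\colon\Sigma^n\Phi\to\MStr$ is a torsion element of $\pi_n(\MStr\wedge\Phi^\vee)$, where $\Phi^\vee$ is the Spanier--Whitehead dual. Its mod $2$ Hurewicz image vanishes, because that of $\gamma$ does. Corollary \ref{cor:homotopy} applies to $\Sigma^{12}\Phi^\vee$, so $x\gamma=0$. Therefore $8x=x\gamma\iota=0$.

The $3$-torsion is annihilated by $3$ \cite{HR}, and there is no $p$-torsion for $p\geq5$ \cite{Giambalvo,Hovey}. The bound is attained by $\Omega_3^{\mathrm{String}}\cong\mZ/24$.
\end{proof}

\subsection{The string orientation and characteristic numbers}
Let $\bar\gamma\colon\MStr\wedge\Phi\to\MStr$ be the module map determined by $\gamma$. Then $\bar\gamma\circ(1\wedge\iota)=8$.

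\begin{cor}\label{cor:section}
The map $\sigma\wedge\Phi$ has a section, and there is a $2$-local map $g\colon\tmf\to\MStr$ with $\sigma g=8$. In particular, for every spectrum $Y$, the cokernel of $\MStr_*Y\to\tmf_*Y$ is $2$-locally annihilated by $8$.
\end{cor}

\begin{proof}
The component of Theorem \ref{thm:main} indexed by the empty partition is $\sigma\wedge\Phi$, followed by the equivalence $\tmf\wedge\Phi\simeq R$. This gives a section $s$. Put $g=\bar\gamma\circ s\circ(1\wedge\iota)$. Since $\sigma$ is a ring map, $\sigma g$ is multiplication by $\sigma\gamma\iota=8$.
\end{proof}

For $z\in\Omega_n^{\mathrm{String}}\otimes\mQ$, let $x_J[z]\in\mQ[v_1,v_2]$ be the image of $z$ under $x_JU$. Its coefficients are rational linear combinations of the Pontryagin numbers of $z$.

\begin{cor}\label{cor:numbers}
If $z$ comes from $\pi_n\MStr_{(2)}$, then $x_J[z]\in(2,v_1,v_2)^{m(J)}\subset\mZ_{(2)}[v_1,v_2]$ for every $J$. Conversely, if these conditions hold, then $8z$ comes from $\pi_n\MStr_{(2)}$.
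\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, the conditions hold exactly when $(1\wedge\iota)_*z$ comes from $\pi_n(\MStr\wedge\Phi)$. This gives the first statement. Applying $\bar\gamma$ gives the second.
\end{proof}

\end{document}
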